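\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\be}{\mathfrak b}
\newcommand{\ut}{\mathfrak u}
\newcommand{\te}{\mathfrak t}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\X}{\mathfrak X}
\newcommand{\mf}{\mathfrak M}
\newcommand{\co}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\bbk}{\Bbbk}
\newcommand{\ap}{\alpha}
\newcommand{\lb}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\hot}{\mathsf{ht}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

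\begin{document}
\title[Line bundles on the Springer resolution]{On the cohomology of line bundles on the Springer resolution in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

We work over an algebraically closed field $\bbk$ of arbitrary characteristic $p\ge 0$. Fix a simple simply connected algebraic group $G$, a Borel subgroup $B$ with unipotent radical $U$, and a maximal torus $T\subset B$. Their Lie algebras are $\g,\be,\ut,\te$. Let $\n$ be one of the $B$-modules $\ut$ and $(\g/\be)^*$, and put $Z=G\times_B\n$. The first choice gives the Springer resolution and the second gives the cotangent bundle of $G/B$. They can differ for small $p$, and we treat both. Each weight $\mu$ determines a line bundle $\cL(\mu)$ on $Z$. This article is about the assertion
\begin{equation}\label{eq:main}
 H^i(Z,\cL(\mu))=0\quad\text{for all $i>0$ and all dominant $\mu$.} \tag{$*$}
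\end{equation}
For $p=0$, it is due to Hesselink \cite{He} if $\mu=0$ and to Broer \cite{Br93} in general. Andersen and Jantzen \cite{AJ} were led to \eqref{eq:main} by the cohomology of Frobenius kernels, and they proved it under restrictions on $p$ and on $\mu$ or the type of $G$. After work of Mehta and van der Kallen on $SL_n$ \cite{MK}, Kumar, Lauritzen, and Thomsen \cite{KLT} established \eqref{eq:main} for all {\it good\/} primes; see also \cite[Ch.\,5]{BK}. They construct a Frobenius splitting of $G\times_BU$ and carry it to $Z$ by a Springer isomorphism. This step is unavailable for the bad primes: $p=2$ outside type $\mathsf A$, $p=3$ in the exceptional types, and $p=5$ in $\mathsf E_8$. The recent extensions of \eqref{eq:main} in \cite{Ka,Gr} concern type $\mathsf A$. As far as I know, the problem has remained open for the bad primes, apart from special weights such as $\mu=0$.

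We prove \eqref{eq:main} for every $p$. The proof is the same for all types and all characteristics, and it uses neither Frobenius splitting nor a theorem of Kodaira type. By the K\"unneth formula, the result extends to all semisimple groups.

The method comes from Panyushev's article \cite{Pa} on Lusztig's $q$-analogues $\mf_\lb^\mu(q)$, which are the graded Euler characteristics of the bundles $\cL(\mu)$. Panyushev filters the trivial bundle with fibre a $G$-module $V$ by the line bundles attached to {\sl all\/} weights of $V$, and he controls the non-dominant weights by Broer's induction lemma \cite{Br94}. We apply these two steps to individual cohomology groups of $B$, rather than to Euler characteristics.

In Section~\ref{s1}, we recall the case $\mu=0$ and give a version of the induction lemma with coefficients.

In Section~\ref{s2}, $V$ is a minuscule or the little adjoint representation. In the second case the negative roots produce first cohomology, which is visible as the minus sign in the formula $\mf_0^{-\gamma}(q)=q^{\hot(\gamma)}-q^{\hot(\gamma)-1}$ \cite[Prop.\,1.5]{Pa}. We kill it by enlarging $V\otimes\co_Z$ with one trivial line bundle for each such root. The use of these representations as generators goes back to Ng\^o and Polo \cite{NP}. The enlargement is analogous to the passage from perverse sheaves to parity sheaves in bad characteristic \cite{JMW}.

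In Section~\ref{s3}, we pass from tensor powers of these representations to $\bbk[G]$ and obtain \eqref{eq:main} (Theorem~\ref{thm:main}). It follows that Broer's vanishing criterion, and his vanishing theorem for the Dolbeault cohomology of $G/B$, hold in every characteristic.

Section~\ref{s4} contains an application. Bezrukavnikov and Mirkovi\'c \cite{BM} constructed a tilting bundle on $T^*(G/B)$, and hence the noncommutative Springer resolution, over $\BZ[1/h!]$, where $h$ is the Coxeter number. Combining Theorem~\ref{thm:main} with the braid group action of \cite{BR}, we show that a tilting bundle exists in every characteristic, and even over $\BZ$.

\subsection*{Main notation}
As in \cite{Ja}, and contrary to \cite{Pa}, the roots of $B$ are negative.

{\bf --} \ $\Delta\supset\Delta^+\supset\Pi$ are the sets of all, positive, and simple roots. The set of short roots is $\Delta_s$, and $\theta_s$ is its dominant element. If there is only one root length, then $\Delta_s=\Delta$.

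{\bf --} \ $\X\supset Q$ are the weight and root lattices, $\X_+$ is the set of dominant weights, $\vp_\ap$ is the fundamental weight of $\ap\in\Pi$, and $\rho=\sum_\ap\vp_\ap$. The linear function $\hot$ equals $1$ on $\Pi$.

{\bf --} \ $W$ is the Weyl group, $\ell$ is its length function, and $(\ ,\ )$ is an invariant inner product. We put
\[
 \X_\flat=\{\mu\in\X\mid (\mu,\gamma^\vee)\ge -1\ \text{ for all }\gamma\in\Delta^+\}\supset\X_+ .
\]

{\bf --} \ $P_\ap\supset B$ is the minimal parabolic subgroup of $\ap\in\Pi$, and $\ut_\ap$ is the Lie algebra of its unipotent radical.

{\bf --} \ All modules over algebraic groups are rational. For a $B$-module $A$, we set $A(\mu)=A\otimes\bbk_\mu$. We write $H^i(B,A)$ for its group cohomology and $H^i(G/B,A)$ for the cohomology of the associated sheaf on $G/B$.

{\bf --} \ $S=\bbk[\n]$, so that $H^i(Z,\cL(\mu))=H^i(G/B,S(\mu))$.

\section{Generalities on line bundles on $Z$}\label{s1}

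\noindent
The following facts hold in any characteristic; see \cite[I.3--I.5, II.4.10, II.5.2]{Ja}.
\begin{itemize}
\item[\sf (A)] Under right translations, $\bbk[G]$ is an injective $G$-module, and $H^i(G/B,A)\simeq H^i(B,\bbk[G]\otimes A)$. If $N$ is a $G$-module, then $H^i(G/B,N\otimes A)\simeq N\otimes H^i(G/B,A)$. Cohomology commutes with direct limits.
\item[\sf (B)] If $H^i(B,\bbk_\nu)\ne0$ for some $i>0$, then $\hot(\nu)<0$.
\item[\sf (C)] If $Y$ is a $P_\ap$-module and $(\nu,\ap^\vee)=-1$, then $H^i(B,Y(\nu))$ and $H^i(G/B,Y(\nu))$ vanish for all $i$.
\item[\sf (D)] If $\ap\in\Pi$ and $n=-(\nu+\rho,\ap^\vee)>0$, then $H^i(G/B,\bbk_\nu)\simeq H^{i-1}(G/B,A)$ for a $B$-module $A$ with weights $\nu+\ap,\dots,\nu+n\ap$, each of multiplicity one.
\end{itemize}

\subsection{The structure sheaf}
The case $\mu=0$ is essentially known, cf.~\cite{AJ} and \cite[II.6.18]{Ja}. We give a proof that visibly covers all $p$ and both choices of $\n$.

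\begin{lm}\label{lm:bott}
{\sf (i)} If $|\nu+\rho|<|\rho|$, then $H^i(G/B,\bbk_\nu)=0$ for all $i$.

{\sf (ii)} If $w\in W$, then $H^i(G/B,\bbk_{w\rho-\rho})=0$ for $i\ne\ell(w)$.
\end{lm}
\begin{proof}
(i) There are finitely many such $\nu$, and we use descending induction on $\hot(\nu)$. A strictly dominant weight has length at least $|\rho|$. So, if $\nu+\rho$ is dominant, then it is orthogonal to a simple root, and {\sf (C)} applies. Otherwise {\sf (D)} applies for some $\ap$. The points $\nu+\rho+j\ap$, $1\le j\le n$, lie on the segment from $\nu+\rho$ to $s_\ap(\nu+\rho)$. Hence the induction hypothesis covers all weights of $A$.

(ii) For $w=1$, this is a case of Kempf's theorem. Otherwise, choose $\ap\in\Pi$ with $\ell(s_\ap w)<\ell(w)$ and apply {\sf (D)}. By (i), the interior points of the segment contribute nothing. Thus $H^i(G/B,\bbk_{w\rho-\rho})\simeq H^{i-1}(G/B,\bbk_{s_\ap w\rho-\rho})$, and we conclude by induction.
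\end{proof}

Put $\tilde\n=\be\subset\g$ if $\n=\ut$, and $\tilde\n=(\g/\ut)^*\subset\g^*$ if $\n=(\g/\be)^*$. Let $\tilde S=\bbk[\tilde\n]$. In both cases, $\tilde\n/\n$ is a trivial $B$-module.

\begin{prop}\label{prop:zero}
We have $H^i(G/B,S)=0$ for $i>0$.
\end{prop}
\begin{proof}
Let $\mathfrak a$ be the ambient module, $\g$ or $\g^*$, and let $\m\subset\mathfrak a^*$ be the annihilator of $\tilde\n$. The weights of $\m$ are the negative roots, each occurring once. If $\nu$ is a weight of $\bigwedge^j\m$, then $\nu+\rho=\frac12\sum_{\gamma\in\Delta^+}\pm\gamma$, with $j$ minus signs. The group $W$ permutes these signed sums. Each of them is obtained from $\rho$ by subtracting positive roots, and only one of them equals $\rho$. Therefore either $|\nu+\rho|<|\rho|$, or $\nu+\rho=w\rho$ with $\ell(w)=j$. By Lemma~\ref{lm:bott}, $H^i(G/B,\bigwedge^j\m)=0$ for $i\ne j$.

The $j$-th term of the Koszul resolution of $\tilde S$ is $\bbk[\mathfrak a]\otimes\bigwedge^j\m$. Hence $H^i(G/B,\tilde S)=0$ for $i>0$. The terms of the Koszul resolution of $S$ over $\tilde S$ are direct sums of copies of $\tilde S$, and the assertion follows.
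\end{proof}

\subsection{The induction lemma with coefficients}
By a {\it $BS$-module\/} we mean an $S$-module with a compatible action of $B$. We call a $BS$-module $M$
\begin{itemize}
\item {\it layered}, if it has a finite filtration whose quotients have the form $N\otimes S$, with $N$ a finite-dimensional $G$-module;
\item {\it acyclic}, if it is layered and $H^i(B,M(\mu))=0$ for all $i>0$ and $\mu\in\X_+$.
\end{itemize}
Layered modules are free over $S$, and a tensor product over $S$ of layered modules is layered. Note that acyclicity refers to the cohomology of $B$, not of $G/B$. For $\mu\in\X_+$, all weights of $S(\mu)$ have nonnegative height. By {\sf (B)}, the module $S$ is therefore acyclic.

For $\ap\in\Pi$, let $x_\ap\in\n^*$ be an equation of the hyperplane $\ut_\ap\subset\ut$ or $(\g/\mathrm{Lie}\,P_\ap)^*\subset(\g/\be)^*$, respectively. It is a $B$-eigenvector of weight $\ap$, and $S/x_\ap S$ is a $P_\ap$-module. The next lemma is the simplest case of Broer's induction lemma, see \cite{Br94} and \cite[Theorem\,1.4]{Pa}.

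\begin{lm}\label{lm:ind}
Let $M$ be layered, $Y$ a $P_\ap$-module, and $(\nu,\ap^\vee)=-1$. Then multiplication by $x_\ap$ induces isomorphisms
\[
 H^i(B,M\otimes Y(\nu+\ap))\xrightarrow{\ \sim\ }H^i(B,M\otimes Y(\nu)),\qquad i\ge0 .
\]
\end{lm}
\begin{proof}
The map of modules is injective. Its cokernel is filtered by modules of the form $(N\otimes S/x_\ap S\otimes Y)(\nu)$, which have no cohomology by {\sf (C)}.
\end{proof}

\begin{cl}\label{cl:flat}
If $M$ is acyclic, then $H^i(B,M(\mu))=0$ for all $i>0$ and $\mu\in\X_\flat$.
\end{cl}
\begin{proof}
If $\mu\in\X_\flat$ is not dominant, then $(\mu,\ap^\vee)=-1$ for some $\ap\in\Pi$. Since $s_\ap$ permutes $\Delta^+\setminus\{\ap\}$, the weight $s_\ap(\mu)=\mu+\ap$ is again in $\X_\flat$. By Lemma~\ref{lm:ind}, we may replace $\mu$ with it. After finitely many steps we reach the dominant element of $W\mu$.
\end{proof}

\section{The minuscule and little adjoint representations}\label{s2}

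\noindent
If $V$ is a $G$-module, then $M\otimes V(\mu)$ is filtered by the modules $M(\mu+\nu)$, where $\nu$ runs over all weights of $V$. This is the filtration behind the weighted sums in \cite[Theorem\,3.2]{Pa}. We want to apply Corollary~\ref{cl:flat} to its quotients.

If $\beta$ is a short root, then $(\beta,\gamma^\vee)\ge-1$ for every root $\gamma\ne-\beta$. Thus, for $\mu\in\X_+$ and $\beta\in\Delta_s$,
\begin{equation}\label{eq:short}
 \mu+\beta\in\X_\flat,\quad\text{unless $\beta$ is negative and $(\mu,\beta)=0$.}
\end{equation}
To deal with the exceptions, we attach to each $\gamma\in\Delta_s^+=\Delta_s\cap\Delta^+$ an extension of $BS$-modules
\begin{equation}\label{eq:E}
 0\to S(-\gamma)\to E_\gamma\to S\to 0 .
\end{equation}
For a short simple root $\ap$, let $Y_\ap$ be the two-dimensional $P_\ap$-module induced from $\bbk_{\vp_\ap}$. It has the $B$-submodule $\bbk_{\vp_\ap-\ap}$, with quotient $\bbk_{\vp_\ap}$. We put $E_\ap=S\otimes Y_\ap(-\vp_\ap)$.

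If $\gamma\in\Delta_s^+$ is not simple, then $(\gamma,\beta^\vee)=1$ for some $\beta\in\Pi$, and $\gamma-\beta=s_\beta(\gamma)\in\Delta_s^+$. So we can fix a chain in $\Delta_s^+$,
\begin{equation}\label{eq:chain}
 \gamma=\gamma_0,\ \gamma_1,\ \dots,\ \gamma_m=\ap\in\Pi,\qquad
 \gamma_j=\gamma_{j-1}-\beta_j,\quad \beta_j\in\Pi,\quad(\gamma_{j-1},\beta_j^\vee)=1 .
\end{equation}
Define $E_\gamma$ as the push-out of $E_\ap$ along $x_{\beta_1}\cdots x_{\beta_m}\colon S(-\ap)\to S(-\gamma)$. The class of this extension has degree $\hot(\gamma)-1$, which is the degree of the negative term of $\mf_0^{-\gamma}(q)$.

\begin{lm}\label{lm:E}
If $M$ is acyclic, $\gamma\in\Delta_s^+$, and $\mu\in\X_+$, then $H^i(B,M\otimes_SE_\gamma(\mu))=0$ for $i>0$.
\end{lm}
\begin{proof}
1) Suppose that $(\mu,\gamma)>0$. The module in question has a filtration with quotients $M(\mu-\gamma)$ and $M(\mu)$. By \eqref{eq:short}, Corollary~\ref{cl:flat} applies to both.

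2) Suppose that $(\mu,\gamma)=0$. As $\gamma=\ap+\beta_1+\dots+\beta_m$ and $\mu$ is dominant, $\mu$ is orthogonal to $\ap$ and to all $\beta_j$ in \eqref{eq:chain}. Thus $(\mu-\gamma_{j-1},\beta_j^\vee)=-1$. By Lemma~\ref{lm:ind}, each of the maps
\[
 x_{\beta_j}\colon M(\mu-\gamma_j)\to M(\mu-\gamma_{j-1})
\]
induces isomorphisms in cohomology. By the five lemma, so does $M\otimes_SE_\ap(\mu)\to M\otimes_SE_\gamma(\mu)$.

Next, $M\otimes_SE_\ap(\mu)=M\otimes Y_\ap(\mu-\vp_\ap)$ and $(\mu-\vp_\ap,\ap^\vee)=-1$. By Lemma~\ref{lm:ind} again, this module has the same cohomology as $M\otimes Y_\ap(\mu-\vp_\ap+\ap)$. The latter has a filtration with quotients $M(\mu)$ and $M(\mu+\ap)$. Since $\ap$ is short and positive, $\mu+\ap\in\X_\flat$, and Corollary~\ref{cl:flat} completes the proof.
\end{proof}

From now on, $V$ denotes the direct sum of the $G$-modules $H^0(G/B,\bbk_\lb)$, where $\lb$ is $\theta_s$ or a dominant minuscule weight. By Weyl's character formula, each weight of $V$ is zero, a short root, or a conjugate of a minuscule weight.

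\begin{thm}\label{thm:hat}
There is a $BS$-module $\hat V\supset V\otimes S$ such that
\begin{itemize}
\item[\sf (i)] $\hat V/(V\otimes S)$ is a finite direct sum of copies of $S$;
\item[\sf (ii)] if $M$ is acyclic, then so is $M\otimes_S\hat V$.
\end{itemize}
\end{thm}
\begin{proof}
First, we claim that
\begin{equation}\label{eq:H2}
 H^2(B,S(\nu))=0\quad\text{for every weight $\nu$ of $V$.}
\end{equation}
If $\nu\notin-\Delta_s^+$, then $\nu\in\X_\flat$ and Corollary~\ref{cl:flat} applies. If $\nu=-\gamma$ with $\gamma\in\Delta_s^+$, then the claim follows from \eqref{eq:E}, because $H^1(B,S)=0$ and, by Lemma~\ref{lm:E}, $H^2(B,E_\gamma)=0$.

Choose a $B$-stable flag $0=V_0\subset V_1\subset\dots\subset V_d=V$ with $V_j/V_{j-1}\simeq\bbk_{\nu_j}$. Let $J=\{j\mid -\nu_j\in\Delta_s^+\}$. For $j\in J$, the extension $E_{-\nu_j}$ is determined by a class in $H^1(B,S(\nu_j))$. By \eqref{eq:H2}, we have $H^2(B,V_{j-1}\otimes S)=0$. Hence this class lifts to $H^1(B,V_j\otimes S)$. Let $c_j\colon B\to V_j\otimes S$ be a cocycle representing a lift, and put
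\[
 \hat V=(V\otimes S)\oplus\bigoplus_{j\in J}Sz_j,\qquad b\cdot z_j=z_j+c_j(b)\quad(b\in B).
\]
This is a $BS$-module satisfying (i). In particular, it is layered.

The $BS$-submodules $\hat V_j=(V_j\otimes S)\oplus\bigoplus_{k\in J,\,k\le j}Sz_k$ form another filtration of $\hat V$, and
\[
 \hat V_j/\hat V_{j-1}\simeq
 \begin{cases}E_{-\nu_j}&\text{if } j\in J,\\ S(\nu_j)&\text{if } j\notin J.\end{cases}
\]
Let $M$ be acyclic and $\mu\in\X_+$. Then $M\otimes_S\hat V(\mu)$ is filtered by the modules $M\otimes_SE_{-\nu_j}(\mu)$ for $j\in J$ and $M(\mu+\nu_j)$ for $j\notin J$. The former have no higher cohomology by Lemma~\ref{lm:E}. For the latter, $\mu+\nu_j\in\X_\flat$, either trivially, or by \eqref{eq:short}, or by the definition of a minuscule weight. So Corollary~\ref{cl:flat} applies to them. This proves (ii).
\end{proof}

\section{The vanishing theorem}\label{s3}

\noindent
By {\sf (A)}, the cohomology of $G/B$ is the cohomology of $B$ with an additional factor $\bbk[G]$. We approximate this factor by tensor powers of $V$. For this we need {\sl submodules\/} of tensor powers, and not merely subquotients. They are provided by Chevalley's exterior power trick.

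\begin{lm}\label{lm:embed}
Every finite-dimensional $G$-submodule $N\subset\bbk[G]$ embeds in a finite direct sum of modules $V^{\otimes m}$, $m\ge0$.
\end{lm}
\begin{proof}
1) Let $K$ be the scheme-theoretic kernel of $G\to SL(V)$. The short roots generate $Q$, and the minuscule weights represent all nonzero classes in $\X/Q$. So the weights of $V$ generate $\X$, and the group scheme $K\cap T$ is trivial. The proper normal subgroup $K(\bbk)$ is central, hence contained in $T$, hence trivial. The Lie algebra of $K$ is a $T$-stable ideal that meets $\te$ trivially. If it were nonzero, it would contain a root vector $e_\gamma$, and then also $[e_\gamma,e_{-\gamma}]\in\te$. But this bracket is nonzero, since $G$ is simply connected. Thus $K$ is trivial, and $G$ is a closed subscheme of $SL(V)\subset\operatorname{End}(V)$.

2) It follows that the matrix coefficients of $V$ generate the algebra $\bbk[G]$. Therefore $N$ is a submodule of $F/F'$, where $F$ is a finite direct sum of tensor powers of $V$ and $F'\subset F$ is a submodule. Let $e=\dim F'$, and let $\omega$ span $\bigwedge^eF'$. Since $G$ has no nontrivial characters, $\omega$ is invariant. The map $v\mapsto\omega\wedge v$ embeds $F/F'$ in $\bigwedge^{e+1}F$. Antisymmetrisation embeds $\bigwedge^{e+1}F$ in $F^{\otimes(e+1)}$ in any characteristic. The last module is a direct sum of tensor powers of $V$.
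\end{proof}

\begin{thm}\label{thm:main}
Let the characteristic of\/ $\bbk$ be arbitrary, and let $Z$ be $G\times_B\ut$ or $T^*(G/B)$. Then
\[
 H^i(Z,\cL(\mu))=0\quad\text{for all $i>0$ and all $\mu\in\X_\flat$.}
\]
In particular, this holds for all dominant $\mu$.
\end{thm}
\begin{proof}
Consider the $BS$-module $I=\bbk[G]\otimes S$. By {\sf (A)}, we have to show that $H^i(B,I(\mu))=0$.

1) {\sl Let $M'\subset M$ be $BS$-modules with $M/M'$ layered. Then every morphism $M'\to I$ extends to $M$.} By induction, we may assume that $M/M'=N\otimes S$ for a finite-dimensional $G$-module $N$. Pushing out along $M'\to I$, we obtain an extension
\[
 0\to I\to M''\to N\otimes S\to0 ,
\]
and it suffices to split it. By {\sf (A)} and Proposition~\ref{prop:zero},
\[
 \Ext^1_B(N,I)=H^1(B,N^*\otimes I)=N^*\otimes H^1(G/B,S)=0 .
\]
So the inclusion $N\subset N\otimes S$ lifts to a $B$-map $N\to M''$. Its $S$-linear extension is the required splitting.

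2) Let $c\in H^i(B,I(\mu))$ with $i>0$. Then $c$ comes from $H^i(B,N\otimes S(\mu))$ for some finite-dimensional $G$-submodule $N\subset\bbk[G]$. By Lemma~\ref{lm:embed}, $N$ embeds in a finite sum $F=\bigoplus_kV^{\otimes m_k}$. Since $\bbk[G]$ is injective, the inclusion $N\to\bbk[G]$ extends to $F$.

Put $\hat F=\bigoplus_k\hat V^{\otimes m_k}$, with tensor powers taken over $S$. By Theorem~\ref{thm:hat}(i), $\hat F$ contains $F\otimes S$ with layered quotient. By part 1), the map $F\otimes S\to I$ extends to $\hat F$. Thus the inclusion of $N\otimes S$ in $I$ factors as
\[
 N\otimes S\to F\otimes S\to\hat F\to I ,
\]
and $c$ comes from $H^i(B,\hat F(\mu))$. Since $S$ is acyclic, repeated use of Theorem~\ref{thm:hat}(ii) shows that $\hat F$ is acyclic. By Corollary~\ref{cl:flat}, $H^i(B,\hat F(\mu))=0$. Hence $c=0$.
\end{proof}

The variety $Z$ and the bundles $\cL(\mu)$ are defined over $\BZ$. Write $S^n$ for the component of degree $n$ in $S$ and $\chi_\lb$ for the Weyl character of $\lb\in\X_+$. With our conventions, the relation between cohomology and $q$-analogues (see \cite[Theorem\,1.1]{Pa}) reads
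\begin{equation}\label{eq:euler}
 \sum_{i,n}(-1)^iq^n\,\mathsf{ch}\,H^i(G/B,S^n(\mu))=\sum_{\lb\in\X_+}\mf_\lb^\mu(q)\chi_\lb .
\end{equation}
It holds for all $p$, because Euler characteristics do not depend on $p$.

\begin{cl}\label{cl:crit}
In any characteristic, the higher cohomology of $\cL(\mu)$ on $Z$ vanishes if and only if $\mu\in\X_\flat$. In this case it also vanishes over $\BZ$. Moreover, $H^0(Z,\cL(\mu))$ is then obtained by base change from $\BZ$, and its graded character is $\sum_\lb\mf_\lb^\mu(q)\chi_\lb$.
\end{cl}
\begin{proof}
If $\mu\notin\X_\flat$, then some $\mf_\lb^\mu(q)$ has a negative coefficient, by Broer's criterion \cite{Br93,Br97} (see \cite[Theorem\,1.2]{Pa}). By \eqref{eq:euler}, some $S^n(\mu)$ has higher cohomology in characteristic zero. By semicontinuity, it has higher cohomology for every $p$.

Let $\mu\in\X_\flat$. Over $\BZ$, the cohomology groups of $S^n(\mu)$ are finitely generated, and the top nonzero one commutes with reduction modulo every prime. By Theorem~\ref{thm:main}, it can only be $H^0$. The last assertion follows from \eqref{eq:euler}.
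\end{proof}

The next statement was known for $p=0$ \cite{Br97} and for good $p$ \cite[\S\,5.2]{BK}.

\begin{cl}
In any characteristic, $H^i(G/B,\Omega^j\otimes\cL)=0$ for $i>j$ and every globally generated line bundle $\cL$ on $G/B$.
\end{cl}
\begin{proof}
Let $\cL$ correspond to $\mu\in\X_+$, and take $\n=\ut$. Each graded component $\tilde S^n$ of $\tilde S=\bbk[\be]$ is filtered by graded components of $S$. By Theorem~\ref{thm:main}, $\tilde S^n(\mu)$ has no higher cohomology on $G/B$. So the exact Koszul complex
\[
 \textstyle 0\to\bigwedge^j(\g/\be)^*\to\bigwedge^j\g^*\to\bigwedge^{j-1}\g^*\otimes\tilde S^1\to\dots\to\tilde S^j\to0
\]
yields a right resolution of $\Omega^j\otimes\cL$ of length $j$ by sheaves without higher cohomology.
\end{proof}

\begin{rmk}
For good $p$, it is also proved in \cite{KLT} that $H^0(Z,\cL(\mu))$ has a good filtration if $\mu\in\X_+$. This does not extend to all bad primes. Take $G$ of type $\mathsf G_2$, $p=3$, and $Z=T^*(G/B)$. By Corollary~\ref{cl:crit}, the summand $H^0(G/B,\g/\be)$ of $H^0(Z,\co_Z)$ has character $\chi_\theta$, where $\theta$ is the highest root. If it had a good filtration, it would be $H^0(G/B,\bbk_\theta)$, in which every nonzero submodule has the weight $\theta$. However, the ideal of $\g$ generated by the short root spaces maps non-trivially to it and does not have this weight. We make no claim about the existence of a Frobenius splitting of $Z$ for bad $p$.
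\end{rmk}

\section{A tilting bundle on the cotangent bundle}\label{s4}

\noindent
In this section, $Z=T^*(G/B)$ and $\tilde Z=G\times_B(\g/\ut)^*$. Then $\tilde Z$ is projective over $\g^*$, and $Z$ is the zero fibre of the smooth map $\tilde Z\to\te^*$. Since each $\tilde S^n$ is filtered by graded components of $S$, Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:tilde}
 H^i(\tilde Z,\cL(\lb))=0\quad\text{for $i>0$ and $\lb\in\X_+$.}
\end{equation}
A vector bundle $\cE$ on $Z$ is said to be {\it tilting\/} if $\Ext^i(\cE,\cE)=0$ for $i>0$ and $\RHom(\cE,\cF)\ne0$ for every nonzero object $\cF$ of the quasi-coherent derived category. In this case, $\RHom(\cE,-)$ identifies $D^b\mathrm{Coh}(Z)$ with the bounded derived category of finitely generated right $\operatorname{End}(\cE)$-modules \cite{HV}.

We follow the construction by reflection functors from \cite{BM}; see also \cite{MR}. In \cite{BM}, the required vanishing comes from the localisation theorem for $\g$-modules, which is used for $p>h$. Here it comes from \eqref{eq:tilde}. For good $p$ one could use \cite{KLT} instead, so the new cases are the bad primes and $\BZ$.

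Let $W_e=W\ltimes\X$ be the extended affine Weyl group, and let $t_\lb\in W_e$ be the translation by $\lb$. Denote by $\Sigma$ the set of simple reflections of $W\ltimes Q$ and by $\Omega\simeq\X/Q$ the group of elements of length zero. The braid group of $W_e$ has generators $T_x$, $x\in W_e$, with $T_xT_y=T_{xy}$ whenever $\ell(xy)=\ell(x)+\ell(y)$. The following result holds without restrictions on $p$.

\begin{thm}[Bezrukavnikov--Riche {\cite[\S\,1]{BR}}; see also \cite{Ri,MR}]\label{thm:BR}
The braid group of $W_e$ acts on $D^b\mathrm{Coh}(\tilde Z)$, up to isomorphism of functors, in such a way that
\begin{itemize}
\item[\sf (i)] $T_{t_\lb}$ is the tensor product with $\cL(\lb)$ for $\lb\in\X_+$;
\item[\sf (ii)] $T_s(\co)\simeq\co$ for $s=s_\ap$, $\ap\in\Pi$;
\item[\sf (iii)] for such $s$, there are an exact functor $R_s$ and, for every $\cF$, distinguished triangles
\begin{equation}\label{eq:tri}
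 \cF\to R_s\cF\to T_s\cF\to\cF[1],\qquad T_s^{-1}\cF\to R_s\cF\to\cF\to T_s^{-1}\cF[1] .
\end{equation}
\end{itemize}
\end{thm}

\noindent
These functors are integral transforms. The kernel of $R_s$ is the structure sheaf of the fibre square of $\tilde Z$ over $G\times_{P_\ap}(\g/\ut_\ap)^*$. This scheme is the union of the diagonal and a second component, and the kernels of $T_s^{\pm1}$ are line bundles on the second component. All these kernels are defined and flat over $\BZ$.

The affine node of the Coxeter graph of $\Sigma$ is either joined to another node by a simple edge or, in types $\tilde{\mathsf A}_1$ and $\tilde{\mathsf C}_r$, moved to another node by $\Omega$. Hence its braid generator is conjugate to some $T_{s_\ap}$. Fixing such a conjugation and applying it to $R_{s_\ap}$, we obtain a functor $R_s$ and triangles \eqref{eq:tri} for every $s\in\Sigma$.

A braid is said to be {\it positive\/} if it has the form $T_{s_1}\cdots T_{s_m}T_\omega$ with $s_j\in\Sigma$ and $\omega\in\Omega$. Positive braids form a monoid that contains every $T_x$.

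\begin{lm}\label{lm:pos}
If $b$ is a positive braid, then $H^i(\tilde Z,b(\co))=0$ for $i>0$.
\end{lm}
\begin{proof}
We use induction on $m$.

1) Suppose that the word $s_1\cdots s_m$ is reduced. Then $b=T_x$, where $x\in Wt_\lb W$ for some $\lb\in\X_+$. For $s\in\Sigma$ and $y\in W_e$, we have $T_{sy}=T_s^{\pm1}T_y$ and $T_{ys}=T_yT_s^{\pm1}$. Hence $b=b_1T_{t_\lb}b_2$, where $b_1$ and $b_2$ lie in the subgroup generated by the $T_{s_\ap}$, $\ap\in\Pi$. This subgroup fixes $\co$. Therefore
\[
 H^i(\tilde Z,b(\co))=\Ext^i(b_1^{-1}(\co),T_{t_\lb}b_2(\co))=H^i(\tilde Z,\cL(\lb)),
\]
and \eqref{eq:tilde} applies.

2) Otherwise, the braid relations allow us to write $b=b'T_s^2b''$, where $b'$ and $b''$ are positive and have $m-2$ letters in total. By induction, $b'b''(\co)$ and $b'T_sb''(\co)$ have no cohomology in positive degrees. Take $\cF=T_sb''(\co)$ in \eqref{eq:tri} and apply $b'$. The second triangle shows that $b'R_s\cF$ has no cohomology in positive degrees. The first triangle then shows the same for $b'T_s\cF=b(\co)$.
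\end{proof}

\begin{thm}\label{thm:tilt}
In every characteristic, $T^*(G/B)$ carries a tilting bundle. These bundles can be obtained by base change from a single tilting bundle defined over $\BZ$.
\end{thm}
\begin{proof}
Let $d=\dim G/B$. For each $n=0,\dots,d$, fix a reduced expression $t_{n\rho}=s_1\cdots s_m\omega$. Let $\tilde\cE$ be the direct sum of the objects
\[
 R_{s_{j_1}}\cdots R_{s_{j_k}}T_\omega(\co),\qquad k\ge0,\quad 1\le j_1<\dots<j_k\le m,
\]
taken over all these expressions.

1) By the first triangle in \eqref{eq:tri}, $\tilde\cE$ is an iterated extension of objects $b(\co)$ with $b$ positive. By the second, it is also an iterated extension of objects $b^{-1}(\co)$ with $b$ positive. Since $\Ext^i(b^{-1}(\co),b'(\co))=H^i(\tilde Z,bb'(\co))$, Lemma~\ref{lm:pos} gives
\[
 \Ext^i(\tilde\cE,\tilde\cE)=H^i(\tilde Z,\tilde\cE\otimes\cL(\lb))=\Ext^i(\tilde\cE,\cL(\lb))=0\qquad(i>0,\ \lb\in\X_+).
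\]
Take for $\lb$ a large multiple of $\rho$. By Serre's theorem, neither $\tilde\cE$ nor its derived dual has cohomology sheaves in positive degrees. So the derived fibres of $\tilde\cE$ lie in degree zero, and $\tilde\cE$ is a vector bundle.

2) Put $\cE=\tilde\cE\vert_Z$. The Koszul resolution of $\co_Z$ on $\tilde Z$ consists of trivial bundles. Hence $\Ext^i(\cE,\cE)=0$ for $i>0$. By the first triangle in \eqref{eq:tri}, each $\cL(n\rho)=T_{t_{n\rho}}(\co)$, $0\le n\le d$, lies in the triangulated category generated by the summands of $\tilde\cE$. The same is then true on $Z$. General sections of $\cL(\rho)$ define a finite map $G/B\to\mathbb P^d$, and hence an affine map $f\colon Z\to\mathbb P^d$. If $\RHom(\cE,\cF)=0$, then $\RHom(\co(n),f_*\cF)=0$ for $0\le n\le d$. By Beilinson's theorem, $f_*\cF=0$, and so $\cF=0$. Thus $\cE$ is tilting.

3) The words defining $\tilde\cE$ do not depend on $\bbk$. Writing them in terms of line bundles and the kernels described above, we obtain a perfect complex $\cE_\BZ$ on $T^*(G/B)$ over $\BZ$ whose derived base change to each $\bbk$ is $\cE$. Its derived fibres lie in degree zero, so it is a vector bundle. The groups $\Ext^i(\cE_\BZ,\cE_\BZ)$ are finitely generated modules over a polynomial ring over $\BZ$. The top nonzero one commutes with base change and has nonzero reduction modulo some prime. By part 2), it occurs for $i=0$. Finally, suppose that $\RHom(\cE_\BZ,\cF)=0$. By part 2), $\cF\otimes^L_\BZ\bbk=0$ for algebraically closed fields $\bbk$ of all characteristics. Hence $\cF=0$.
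\end{proof}

\end{document}
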